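\documentclass[a4paper,12pt]{amsbook}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem*{teos}{Theorem}
\newtheorem{teo}{Theorem}[chapter]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{dhef}[teo]{Definition}
\newtheorem{oss}[teo]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Bs}{\operatorname{Bs}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\title{Murphy's Law for Holomorphic Maps\\ to a Calabi--Yau Threefold}
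\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\chapter*{Introduction}

Since the work of Kodaira, Spencer and Kuranishi, a deformation problem has been described by a tangent space, an obstruction space and a system of equations. The two spaces are computed by cohomology. The equations are much harder to find, and for most problems it is not known which equations can occur.

For holomorphic maps the two spaces were determined by E.~Horikawa \cite{Ho}. D.~Iacono \cite{Ia} constructed a differential graded Lie algebra that encodes the equations, and used it to prove that a semiregularity map annihilates the obstructions when the manifolds are K\"ahler and the target is fixed. She also stressed how little is known about the classes that really are obstructions. We study this question for maps from curves to a Calabi--Yau threefold.

\medskip

By a \emph{Calabi--Yau threefold} we mean a smooth connected complex projective threefold $X$ with trivial canonical bundle and $H^1(X,\cO_X)=0$. Let $C$ be a compact nodal curve and $f:C\to X$ an immersion, that is, an unramified map. We denote by $\Def(f)$ the functor of infinitesimal deformations of $C$ and $f$, with $X$ fixed. For connected $C$, it is the completion at $f$ of the Kontsevich stack $\overline{\mathcal M}_g(X,\beta)$.

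The normal bundle $N$ of $f$ has rank two and determinant $\omega_C$. Hence the obstruction space $H^1(C,N)$ is dual to the tangent space $H^0(C,N)$. Semiregularity gives no information, because it takes values in $H^3(X,\Omega_X^1)=0$. There is a constraint of a different kind: the equations are the partial derivatives of a single power series $W$, the \emph{potential}, so that
$$
\Def(f)\cong\Crit(W).
$$
This idea goes back to E.~Witten \cite{Wi} and to S.~Donaldson and R.~Thomas \cite{DT}. It was established by H.~Clemens \cite{Cl} for smooth curves, and by C.~Brav, V.~Bussi and D.~Joyce \cite{BBJ} for coherent sheaves.

It is natural to ask whether there are further constraints. R.~Vakil \cite{Va} proved that the spaces of stable maps to projective spaces satisfy \emph{Murphy's law}: up to smooth factors, they have every singularity defined over the integers. His theorem does not apply to a Calabi--Yau target. In the work of S.~Katz \cite{Ka} and F.~Ferrari \cite{Fe}, potentials are computed from the transition functions of a noncompact threefold, which one is free to choose. A given projective threefold, such as the very general quintic, leaves no such freedom. As far as we know, no universality theorem for curves was available on any projective Calabi--Yau threefold.

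We prove two such theorems, on all of them. Let $k\subset\C$ be the algebraic closure of the field of moduli of $X$ (see Lemma~\ref{field}). It always contains $\overline\Q$.

\begin{teos}[A]
Let $X$ be a Calabi--Yau threefold, and let $Z\subset\A^n$ be defined by polynomials $h_1,\dots,h_r\in k[x_1,\dots,x_n]$ vanishing at the origin. There is an immersion $f:C\to X$ of a connected nodal curve such that $\Def(f)$ is the product of a smooth germ and the formal critical locus at the origin of
$$
\sum_i\sigma_ih_i(x)+\sum_{i\le j}y_{ij}\sigma_i\sigma_j .
$$
In particular, $\Def(f)$ is a square-zero thickening of the germ of $Z\times\A^N$, for some $N$. Murphy's law holds for the reduced stacks $\overline{\mathcal M}_g(X,\beta)_{\mathrm{red}}$, with $X$ fixed.
\end{teos}

Nilpotents have to be allowed in such a statement, since not every scheme is a critical locus. For isolated curves we obtain the scheme structure exactly, with no smooth factor.

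\begin{teos}[B]
Let $X$ be a Calabi--Yau threefold and let $F\in k[[x_1,\dots,x_n]]$ have an isolated critical point at the origin. There is an immersion $f:C\to X$ of a connected nodal curve such that
$$
\Def(f)\cong\Spec\frac{\C[[x_1,\dots,x_n]]}{(\de F/\de x_1,\dots,\de F/\de x_n)} .
$$
More generally, for every $F\in(x)^2\subset k[[x]]$ and every $m$, there is such an immersion with $\Def(f)\cong\Crit(F')$ and $F'\equiv F$ modulo $(x)^m$.
\end{teos}

Thus, to any finite order, the existence of a potential is the only restriction on the equations. The field $k$ cannot be enlarged, because every isolated point of $\overline{\mathcal M}_g(X,\beta)$ is defined over it.

The theorems have two limits. Our curves are reducible and are not embedded, so we prove nothing about smooth sources or Hilbert schemes. We also do not know whether every non-isolated critical locus occurs exactly.

\medskip

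We glue smooth linear sections of $X$ at some of their common points, and call the result a \emph{linkage}. Its potential has the form
$$
W=\sum_e\sigma_eg_e+O(\sigma^2),
$$
where $\sigma_e$ smooths the node $e$ and $g_e=0$ is the condition that the two branches still meet. The functions $g_e$ can be prescribed by projective geometry. The difficulty is in the terms of higher order in $\sigma$, which we cannot compute. We absorb them by means of \emph{springs}: these are linkages with a parameter that changes the quadratic term and leaves the incidence conditions unchanged.

Several ingredients come from elsewhere. The encoding of equations by incidences is the method of von Staudt and N.~Mn\"ev \cite{Mn}, which is also the basis of \cite{Va}. The mechanical terminology follows the universality theorem of M.~Kapovich and J.~Millson \cite{KM}. Attaching curves in order to alter a normal bundle is the technique of T.~Graber, J.~Harris and J.~Starr \cite{GHS}. Our potential is an algebraic form of the one in \cite{Cl,Wi}, obtained as the usual generating function of a Lagrangian intersection.

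\medskip

\emph{Chapter 1} constructs the potential of a linkage. In \emph{Chapter 2} we show that a linkage can force finitely many linear sections to move in any prescribed algebraic way. \emph{Chapter 3} contains the construction of springs and the proof of Theorem A. Theorem B is deduced in \emph{Chapter 4}.

\chapter{The potential of a linkage}

In this chapter we define linkages and express their deformation functors as critical loci (Theorem~\ref{potential}). We shall need to know how the potential changes when a node is unglued.

\medskip\noindent{\bf Note.} We fix a Calabi--Yau threefold $X$ and the square $L$ of a very ample line bundle. The tangent bundle is $\Theta_X$. By Hodge symmetry and Serre duality, $H^0(X,\Theta_X)=H^0(X,\Omega^2_X)=0$.

\section{Linear sections and linkages}

If $X$ is defined over a field $k$ and $\de$ is a derivation of $k$, we denote by $X^\de$ the first order deformation obtained by the base change $1+\eps\de:k\to k[\eps]$.

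\begin{lem}\label{field}
The pair $(X,L)$ is defined over an algebraically closed field $k\subset\C$, of finite transcendence degree, such that $X^\de$ is nontrivial for every derivation $\de\ne0$ of $k$.
\end{lem}

\begin{proof}
Since $H^0(\Theta_X)=0$, the moduli stack of polarized varieties over $\Q$ is Deligne--Mumford and of finite type near $(X,L)$. Choose a complex point of an \'etale chart lying over $(X,L)$. Let $k$ be the algebraic closure in $\C$ of the residue field of its image in the chart. A nonzero derivation of $k$ gives a nonzero tangent vector to the chart, hence a nontrivial deformation of $(X,L)$. Since $H^1(\cO_X)=0$, the underlying deformation of $X$ is nontrivial.
\end{proof}

From now on we work over $k$. We fix a nonzero $3$-form $\Omega$ and put $V=H^0(X,L)$. Points of $\PP(V)$ are surfaces in $X$. We use the same letter for a projective subspace of $\PP(V)$ and for the corresponding vector subspace of $V$.

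A line $P\subset\PP(V)$ is \emph{smooth} if its base scheme $C_P$ is a smooth curve. The Koszul complex, Kodaira vanishing and $H^1(\cO_X)=0$ give the following facts.
\begin{itemize}
\item[-] The curve $C_P$ is connected, its canonical bundle is $L^2$, and $H^0(C_P,L)=V/P$.
\item[-] Its normal bundle has space of sections $\Hom(P,V/P)$. Hence its deformations in $X$ are prorepresented by the completion of $\Gr(2,V)$ at $P$.
\item[-] If a plane in $\PP(V)$ has finite base scheme, it contains every section of $L$ that vanishes on this scheme.
\end{itemize}

\begin{dhef}
A \emph{linkage} $\Lambda$ consists of a finite family of smooth lines $P_c$, with repetitions allowed, and a finite set of \emph{joints}. A joint is a pair of indices $c\ne c'$ together with a common point of the curves $C_c=C_{P_c}$ and $C_{c'}$ at which their tangent lines are different. The joints involving a given index must lie at distinct points.
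\end{dhef}

Gluing the curves at the joints gives a nodal curve $C$ and an immersion $f_\Lambda:C\to X$. We call $\Lambda$ connected if $C$ is. Let $M$ be the product of the completions of $\Gr(2,V)$ at the $P_c$.

At each joint choose formal coordinates on $X$ such that
$$
\Omega=dz_1\wedge dz_2\wedge dz_3
$$
and the two branches are the $z_1$-axis and the $z_2$-axis. To obtain them, first make the branches coordinate axes, and then replace $z_3$ by the integral from $0$ to $z_3$ of the coefficient of $\Omega$.

Given deformations of the two branches over an Artin ring $A$, their projections to the plane $(z_1,z_2)$ have a unique common $A$-point. The \emph{gap} is the value of $z_3$ over this point on the second branch, minus its value on the first. It vanishes if and only if the branches have a common $A$-point. Each joint $e$ thus has a gap $g_e\in\cO_M$. Its differential is the difference of the two normal vectors, taken modulo both tangent lines.

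\section{Approximate deformations}

On each $C_c$ choose a point $q_c$ which is not a joint. Choose formal coordinates at $q_c$ in which $\Omega=dz_1\wedge dz_2\wedge dz_3$ and $C_c$ is the $z_1$-axis. Sections of the normal bundle $N_c$ over the punctured formal disc are then pairs $(a,b)$ of Laurent series in $z_1$. We pair them by
$$
\langle(a,b),(a',b')\rangle=\Res\,(ab'-ba')\,dz_1 .
$$
Finally, choose a space of polar parts $E_c\subset(z_1^{-1}k[z_1^{-1}])^2$ that maps isomorphically onto $H^1(C_c,N_c)$.

Let $C_c^\circ$ be the affine curve obtained from $C_c$ by removing $q_c$ and the joints. A \emph{neck} over $A$ is a flat deformation of the subscheme $z_1z_2=z_3=0$ of formal $3$-space. A deformation of $C_c^\circ\to X$, or a neck, restricts at each of its ends to a deformation of a punctured formal disc. We write it as a graph over the corresponding axis and call it a \emph{loop}. So a loop along the $z_1$-axis is a pair $(z_2,z_3)$ of elements of $\mm_A\otimes k((z_1))$, and a loop along the $z_2$-axis is a pair $(z_3,z_1)$ of elements of $\mm_A\otimes k((z_2))$.

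\begin{dhef}
An \emph{approximate deformation} of $\Lambda$ over $A$ consists of a deformation of each $C_c^\circ\to X$ and, for each joint $e$, a neck and an element $\eps_e\in\mm_A$. We require that:
\begin{itemize}
\item[i)] on the first branch of $e$, the loop of the curve equals that of the neck;
\item[ii)] on the second branch, it is obtained from that of the neck by adding $\eps_e$ to $z_3$;
\item[iii)] the polar part $o_c$ of the loop at $q_c$ belongs to $E_c\otimes\mm_A$.
\end{itemize}
We denote this functor by $\cU_\Lambda$.
\end{dhef}

Pairing with the regular part of the loop at $q_c$ defines $r_c\in E_c^\vee\ot\mm_A$. For each joint put $\sigma_e=\Res z_2\,dz_1$, computed on the first loop of the neck.

\begin{lem}\label{coords}
The functor $\cU_\Lambda$ is prorepresented by the power series ring in the coordinates $(r,\sigma)$. The subfunctor $o=\eps=0$ is isomorphic to $\Def(f_\Lambda)$.
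\end{lem}

\begin{proof}
Each $C_c^\circ$ is smooth and affine, and $z_1z_2=z_3=0$ is a complete intersection. Hence their deformations lift along small extensions, and the liftings form torsors under the normal sections. For the first claim it therefore suffices to solve a linear problem: there must be unique normal sections and scalars $\eps_e$ with prescribed $r$, $\sigma$ and prescribed errors in i)--iii).

A normal section of the neck has loops
$$
\bigl(\sigma/z_1+a_1(z_1),\ b_1(z_1)\bigr),\qquad
\bigl(b_2(z_2),\ \sigma/z_2+a_2(z_2)\bigr),
$$
where $a_i,b_i$ are arbitrary power series with $b_1(0)=b_2(0)$. The data therefore determine the polar parts of the section of $N_c$ at the joints, and its polar part at $q_c$ modulo $E_c$. Since $E_c\cong H^1(N_c)$, such a section exists and is unique modulo $H^0(N_c)$. By Serre duality $r_c$ identifies $H^0(N_c)$ with $E_c^\vee$, which removes the ambiguity. The regular parts then determine $a_i$, $b_i$ and $\eps_e$.

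For the second claim, restriction maps $\Def(f_\Lambda)$ to the subfunctor $o=\eps=0$. Liftings for the latter are governed by the two-term complex of sections of $N$ on the $C_c^\circ$, on the completions at the removed points, and on the punctured discs. This complex computes $H^*(C,N)$. So restriction is bijective on tangent spaces and injective on obstructions. Its target is prorepresentable, hence it is an isomorphism (see \cite[Section 1.1]{Ia}).
\end{proof}

Let $\Lambda-e$ be the linkage without the joint $e$. An approximate deformation of $\Lambda-e$ has two regular branches at $e$. Translating the second one back by the gap produces a neck with $\sigma_e=0$. The resulting map preserves the coordinates of Lemma~\ref{coords}, and so
\begin{equation}\label{unglue}
\cU_{\Lambda-e}=\cU_\Lambda\cap\{\sigma_e=0\},\qquad
\eps_e|_{\sigma_e=0}=\text{the gap at }e .
\end{equation}
In the same way $r$ is a coordinate system on $M$, and $M=\cU_\Lambda\cap\{\sigma=0\}$. We use $r$ to identify the ring of $\cU_\Lambda$ with $\cO_M[[\sigma]]$.

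\section{The potential}

\begin{teo}\label{potential}
There is a unique $W_\Lambda\in\cO_M[[\sigma]]$ vanishing at the origin such that
$$
dW_\Lambda=\sum_c\langle o_c,dr_c\rangle+\sum_e\eps_e\,d\sigma_e .
$$
It has the following properties:
\begin{itemize}
\item[i)] $\Def(f_\Lambda)\cong\Crit(W_\Lambda)$;
\item[ii)] $W_\Lambda|_{\sigma_e=0}=W_{\Lambda-e}$, and the potential of a disjoint union is the sum of the potentials;
\item[iii)] $W_\Lambda=\sum_e\sigma_eg_e+\sum_{e,e'}Q_{ee'}\sigma_e\sigma_{e'}+O(\sigma^3)$, where $Q_{ee'}=Q_{e'e}\in\cO_M$ depends only on the curves involved in $e$ and $e'$, and vanishes if these joints have no curve in common.
\end{itemize}
\end{teo}

\begin{proof}
We must show that the displayed $1$-form is closed. In this proof $\delta$ is the exterior derivative on $\cU_\Lambda$. To a loop of the universal family we attach the $2$-form
$$
\Res(\delta z_2\wedge\delta z_3)\,dz_1\qquad\text{or}\qquad
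\Res(\delta z_3\wedge\delta z_1)\,dz_2,
$$
according to its axis.

For each $C_c^\circ$ and each neck, the sum of these forms over the ends is zero. Indeed, two vector fields on $\cU_\Lambda$ give two normal sections. Contracting them with $\Omega$ gives a section of the relative dualizing sheaf, whose residues are the values of our $2$-forms. Over an Artin ring, a deformation of $C_c^\circ$ is trivial as an abstract curve, so the residue theorem applies. A neck has ring $A[[u,v]]/(uv-t)$ and dualizing generator $du/u=-dv/v$, so its two residues are opposite.

The last observation, applied to $z_2\,dz_1$, also shows that $\Res z_1\,dz_2=\sigma_e$ on the second loop of the neck. Adding $\eps_e$ to $z_3$ therefore changes the $2$-form of this loop by $\delta\eps_e\wedge\delta\sigma_e$. The $2$-form of the loop at $q_c$ is $\delta\langle o_c,\delta r_c\rangle$, because the polar parts and the regular parts are both isotropic. Summing over the ends of all the $C_c^\circ$, we get
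$$
\sum_c\delta\langle o_c,\delta r_c\rangle+\sum_e\delta\eps_e\wedge\delta\sigma_e=0 .
$$
The formal Poincar\'e lemma now gives $W_\Lambda$.

The partial derivatives of $W_\Lambda$ are the components of $o$ and $\eps$, so i) follows from Lemma~\ref{coords}. Property ii) follows from \eqref{unglue}. On $M$ we have $o=0$ and $\eps_e=g_e$, which gives the expansion in iii). The assertion on $Q_{ee'}$ follows from ii), by removing all the other joints.
\end{proof}

\section{Elimination of joints}

We say that a power series $W$ \emph{reduces} to $W'$ if a formal change of coordinates turns $W$ into the sum of $W'$ and a nondegenerate quadratic form in separate variables. In this case $\Crit(W)\cong\Crit(W')$. We use the splitting lemma in the following form: if $W$ is critical at the origin and its Hessian in a subset of the variables is nondegenerate, then $W$ reduces to its restriction to the locus where the derivatives in those variables vanish.

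\begin{lem}\label{elim}
Let $w=(w_i)_{i\in I}$ and $\sigma=(\sigma_e)_{e\in I\sqcup J}$. Suppose that
$$
W=W_0(u)+\sum_{i\in I}\sigma_iw_i+\sum_{j\in J}\sigma_jg_j(u,w)+Q(u,w;\sigma)+O(\sigma^3)
$$
is critical at the origin, with $Q$ quadratic in $\sigma$. Eliminating $w$ and $\sigma_I$ reduces $W$ to
$$
W_0(u)+\sum_{j\in J}\sigma_jg_j(u,0)+Q(u,0;\tilde\sigma)+O(\sigma_J^3),
$$
where $\tilde\sigma_j=\sigma_j$ and $\tilde\sigma_i=-\sum_j\sigma_j\,\dfrac{\de g_j}{\de w_i}(u,0)$.
\end{lem}

\begin{proof}
The Hessian in $(w,\sigma_I)$ has the form $\left(\begin{smallmatrix}0&1\\1&*\end{smallmatrix}\right)$. The solution of $\de_wW=\de_{\sigma_I}W=0$ satisfies $w=O(\sigma_J)$ and $\sigma_I=\tilde\sigma_I+O(\sigma_J^2)$. On substituting it, the terms bilinear in $w$ and $\sigma$ cancel modulo $O(\sigma_J^3)$.
\end{proof}

A linkage is \emph{transversal} if the differentials $dg_e$ are linearly independent. By Lemma~\ref{elim} with $J$ empty, its potential then reduces to the zero function on the smooth germ $\{g_e=0\}\subset M$. This germ is therefore $\Def(f_\Lambda)$.

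\chapter{Linkages with prescribed motion}

This chapter is devoted to the following auxiliary result.

\begin{teo}\label{control}
Let $(B,b)$ be a smooth pointed $k$-variety and let $\Xi\subset X$ be finite. Let $P_1,\dots,P_n:B\to\Gr(2,V)$ be morphisms whose values at $b$ are smooth lines. After replacing $B$ by an \'etale neighbourhood of $b$, there is a family of connected transversal linkages over $B$ such that:
\begin{itemize}
\item[i)] the $P_i$ are among its lines, and at $b$ their joints avoid $\Xi$;
\item[ii)] at each closed point, the completion of $B$ maps isomorphically onto $\Def(f_\Lambda)$.
\end{itemize}
\end{teo}

We first build a linkage with redundant joints, for which only a first order computation is needed. The redundant joints are discarded at the end.

\section{Two nets}

Let $s_1,\dots,s_6\in V$ be independent, and let $\Pi_1$ and $\Pi_2$ be the planes spanned by the first three and by the last three. A subspace is \emph{rational} if it is spanned by $\Q$-linear combinations of the $s_j$. Let $\pi_i:X\dashrightarrow\Pi_i^\vee$ send a point to the line of members of $\Pi_i$ through it, and put
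$$
\varphi=(\pi_1,\pi_2):X\dashrightarrow\PP^2\times\PP^2 .
$$
A line in $\Pi_1$ is \emph{good} if it is smooth and its curve avoids $\Bs\Pi_2$.

\begin{lem}\label{nets}
Given smooth curves $C_1,\dots,C_n\subset X$, the $s_j$ can be chosen so that:
\begin{itemize}
\item[a)] every rational line is smooth, every rational plane has finite reduced base scheme, and every rational $3$-space has empty base scheme;
\item[b)] every member of $\Pi_1$ has finitely many singular points, none of them in $\Bs\Pi_2$;
\item[c)] $\varphi$ is an immersion on an open set $X^\circ$ whose complement has codimension at least two;
\item[d)] $\pi_1$ is a submersion along each $C_i$, its restriction to $C_i$ is an immersion, and $\pi_1(x)$ is good for general $x\in C_i$.
\end{itemize}
\end{lem}

\begin{proof}
Put $m=\dim\PP(V)$. The pairs $(x,H)$ with $H$ singular at $x$ form an irreducible variety of dimension $m-1$. Since $L$ is the square of a very ample bundle, some $H$ has an ordinary double point. So the pairs for which the singularity is not isolated form a proper closed subset. Its image in $\PP(V)$ has dimension at most $m-3$, and a general plane avoids it.

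Next, $V$ generates $1$-jets. At a given point of $X$, it is therefore a condition of codimension at least two on a net to have a base point, to fail to be a submersion, or to have its fibre tangent to a given direction. With Bertini's theorem, this shows that b), c) and d) hold outside a hypersurface of $V^6$.

The lines, planes and $3$-spaces excluded in a) lie in hypersurfaces of three Grassmannians. Let $k_0\subset k$ be a finitely generated field over which these four hypersurfaces are defined. Then all our conditions follow from the nonvanishing of a set of nonzero polynomials on $V^6$, with coefficients in $k_0$ and degrees less than a fixed integer $D$. Take the point with coordinates $\theta,\theta^D,\theta^{D^2},\dots$, where $\theta\in k$ has sufficiently large degree over $k_0$. None of the polynomials vanishes there.
\end{proof}

\begin{oss}\label{bertini}
Rational lines in $\Pi_1$ are good. Let $H\in\Pi_1$ be arbitrary. By a), each net spans the cotangent space of $X$ at its base points. Hence b) and Bertini's theorem show that all but finitely many lines of $\Pi_1$ through $H$ are good, and that the line $H+K$ is smooth for general $K\in\Pi_2$.
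\end{oss}

\section{First order incidences}

A first order deformation of a line $P$ is an element $a_P\in\Hom(P,V/P)$. Suppose that $P$ and $P'$ meet at $H=[s]$ and are joined at $p$. Their tangent lines at $p$ span the tangent plane of $H$. Hence the joint is preserved to first order if and only if $a_P(s)-a_{P'}(s)$ vanishes at $p$.

We say that $P$ and $P'$ are \emph{fully joined} if the plane $P+P'$ has finite reduced base scheme and they are joined at all its points. All these joints are preserved if and only if
\begin{equation}\label{meet}
a_P(s)-a_{P'}(s)\in P+P' .
\end{equation}

\begin{lem}\label{junction}
Let $\ell_1,\dots,\ell_j$, with $j\ge2$, be distinct lines of $\Pi_1$ through $H=[s]$. Let $T=H+K$ and $T'=H+K'$, with $K\ne K'$ in $\Pi_2$, and suppose that $T$ and $T'$ are fully joined to every $\ell_i$. In any first order deformation preserving these joints, all these lines pass through a common deformation of $H$.
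\end{lem}

\begin{proof}
By \eqref{meet},
$$
a_T(s)-a_{T'}(s)\in(\ell_1+T+T')\cap(\ell_2+T+T')=T+T' .
$$
So $a_T(s)$ and $a_{T'}(s)$ have a common representative $s'\in V$. Then $a_{\ell_i}(s)-s'\in(\ell_i+T)\cap(\ell_i+T')=\ell_i$. The common point is $[s+\eps s']$.
\end{proof}

A linear map $a:\Pi_1\oplus\Pi_2\to V$ induces a deformation of every line in $\Pi_1\oplus\Pi_2$. It preserves every joint between lines that meet.

\begin{prop}\label{scaffold}
Let $\Xi\subset X$ be finite. Every finite set of rational lines of $\Pi_1$ and $\Pi_2$ is contained in a connected linkage of rational lines, with joints outside $\Xi$, such that every first order deformation preserving the joints is induced by a linear map $\Pi_1\oplus\Pi_2\to V$.
\end{prop}

\begin{proof}
Every rational line of a plane can be constructed by joins and intersections from four rational lines in general position. We may therefore include the given lines of $\Pi_i$ in an ordered rational arrangement with a set of \emph{marked points}, as follows. The first four lines are in general position and their six intersections are marked. Each later line joins two marked points, each of which lies on two earlier lines.

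Fix rational affine coordinates $(x,y)$ on each plane and add the \emph{grid lines} $x=1,\dots,m$ and $y=1,\dots,m$. Each is constructed from the previous one in a bounded number of steps. So there are $O(m)$ marked points and $m^2$ grid points.

To each marked point of either plane assign two grid points of the other plane, not on a common grid line. We require the assigned points to be distinct and unmarked. We also require that an assigned point of $\Pi_i$, viewed as a surface, contain no point of $\Xi\setminus\Bs\Pi_i$. Each choice excludes only $O(m)$ grid points, so this is possible for large $m$.

For a marked point $H$ with assigned point $K$, add the line $T=H+K$. Join it fully to all the lines of the arrangement through $H$, and to the two grid lines through $K$.

By our choices, a given line spans distinct planes with the different lines joined to it. Two such planes span a rational $3$-space, so their base schemes are disjoint. Thus we have a linkage, and it is clearly connected. If $K\in\Pi_i$, a joint of $T$ lies on the surfaces $H$ and $K$. It is not in $\Bs\Pi_i$, because $H+\Pi_i$ is a rational $3$-space. Hence it is not in $\Xi$.

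Consider a first order deformation preserving the joints. By Lemma~\ref{junction}, the lines through each marked point remain concurrent. In each plane choose a basis $e_1,e_2,e_3$ of vertices of the first three lines, such that the fourth line contains $e_1+e_2$ and $e_1+e_3$. After subtracting the deformation induced by a linear map, the three vertices are fixed. After subtracting a diagonal map, the two other points are fixed too. By induction, all the lines of both arrangements and all the marked points are then fixed.

Finally, let $T=H+K$ with $K=[s]$, and let $\ell,\ell'$ be the grid lines through $K$. By \eqref{meet}, $a_T(s)\in(T+\ell)\cap(T+\ell')=T$. Since $T$ also passes through the fixed point $H$, it is fixed.
\end{proof}

\section{Proof of Theorem \ref{control}}

Choose the nets by Lemma~\ref{nets}, applied to the curves $C_i$ of the lines $P_i(b)$. We replace $B$ by affine \'etale neighbourhoods of $b$ whenever necessary. All conditions of general position are imposed at $b$.

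\medskip

\emph{Step 1. Guides and anchors.} Along $C_i$, the kernel of $d\pi_1$ is a line subbundle of the normal bundle. It is isomorphic to $L^{-3}$, so it has no sections. We can therefore choose finitely many general points $x\in C_i\setminus\Xi$ such that a normal section tangent to the fibres of $\pi_1$ at all of them is zero. Extend each $x$ to a section over $B$ of the family of curves $C_{P_i}$. We call the moving line $\pi_1(x)$ a \emph{guide}, and join it to $P_i$ at $x$.

Let $G$ be a reduced bihomogeneous equation of the closure of $\varphi(X^\circ)$, and let $d$ be its total degree. The points $x\in X^\circ$ with $\pi_2(x)$ rational and $\pi_1(x)$ good are Zariski dense. Choose finitely many of them such that no nonzero section of $L^d$ vanishes at all of them. For each of them, join the constant lines $\pi_1(x)$ and $\pi_2(x)$ at $x$. We call $\pi_1(x)$ an \emph{anchor}.

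\medskip

\emph{Step 2. A plane figure.} We construct finitely many labelled points and lines in $\Pi_1$, varying regularly over $B$, and a list of incidences that hold identically. Some of these elements are rational and constant, and are declared \emph{fixed}.

Fix a general rational line, the \emph{axis}, with a general rational affine coordinate. Fix also a general rational line $\ell_0$ and a general rational point $O$. For a guide or anchor $\ell$, let $c$ be its intersection with the axis, and let $c'$ be the projection of $\ell\cap\ell_0$ from $O$ to the axis. Then $c,c'\in\cO(B)$, and $\ell$ is recovered from them by two joins and one intersection. The auxiliary line is good by Remark~\ref{bertini}.

Write $\cO(B)=R\otimes_{R_0}k$, where $R_0\subset k$ and the $R_0$-algebra $R$ are finitely generated over $\Q$. We may assume that all the $c,c'$ come from $R$, and that those of the anchors come from $R_0$. Present the $\Q$-algebra $R$ by generators $v_i$, including these elements, and by relations of the forms
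$$
v_i=1,\qquad v_i+v_j=v_l,\qquad v_iv_j=v_l .
$$
Regard each $v_i$ as a moving point of the axis.

We express the relations by the constructions of von Staudt, in rational affine coordinates where the axis is the first coordinate line. The parallel to the line joining $(0,1)$ and $(v,0)$, drawn through $(u,1)$, meets the axis at $u+v$. Drawn through $(0,u)$, it meets the axis at $uv$. The points $(u,1)$ and $(0,u)$ are obtained from $(u,0)$ by projections in fixed directions. None of these steps degenerates, whatever the values of $u$ and $v$. Apply to this part of the figure a general rational projectivity fixing the axis pointwise. By Remark~\ref{bertini}, all its lines become good.

Lastly, we give each point two \emph{reference lines}. For a point which is not fixed, they join it to two new general fixed points. For a fixed point, including these new ones, they are two general fixed lines through it. The reference lines of a point are good, and differ from each other and from the other lines incident with that point.

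Consider a first order deformation of the figure inside $\PP(V)$ that preserves the incidences and the fixed elements. The points $v_i$ move along the axis, and determine the motion of everything else by joins and intersections. Their velocities satisfy the linearized relations. Hence the deformation is given by a $\Q$-derivation $\delta:R\to k$ at the point $b$.

\medskip

\emph{Step 3. The linkage.} We use all the lines of the figure, identifying fixed lines that coincide. Consider in turn each incidence of a point $H$ with a line $\ell$ other than its reference lines. Choose two general rational points $K\in\Pi_2$. For each of them add the line $T=H+K$, which is smooth by Remark~\ref{bertini}. Join $T$ fully to $\ell$ and to the two reference lines of $H$.

This is possible because these three lines are good: a general $K$ cuts their curves transversally, away from all earlier joints. The three sets of joints are disjoint on $C_T$, because $K$ avoids $\Bs\Pi_1$.

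The net $\Pi_2$ cuts a pencil on $C_T$, and a general member of a pencil has a simple zero outside any given finite set. So we can also join $T$ to $(L^3)+1$ general rational lines of $\Pi_2$ through $K$, at one new point each. Here $(L^3)$ is the degree of $L$ on $C_T$.

Now apply Proposition~\ref{scaffold} to the fixed lines of the figure and to all the lines of $\Pi_2$ used so far, avoiding all the existing joints. We obtain a connected linkage. Every joint extends over $B$, either by construction or because it is a reduced base point of a moving plane.

\medskip

\emph{Step 4. First order deformations.} We claim that $T_bB$ maps isomorphically onto the common kernel of the $dg_e$. The map is injective, because the reference lines record the motion of the $v_i$.

Take an element of the kernel. By Proposition~\ref{scaffold}, it is induced on the rational linkage of Step 3 by a linear map $a:\Pi_1\oplus\Pi_2\to V$. Subtract for the moment the deformation induced by $a$. Lemma~\ref{junction} then gives a deformation of the figure as in Step 2, hence a derivation $\delta:R\to k$. For a line $T=H+K$ with $K=[s]$, the section $a_T(s)$ has more zeros than its degree, so it vanishes. Thus the motion of $T$ is also determined by $\delta$.

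Extend $\delta|_{R_0}$ to a derivation $\de$ of $k$. With respect to the basis $s_j+\eps a(s_j)$, the deformed anchor at $x$ has coordinates $\pi_1(x)+\eps\,\de\pi_1(x)$, while $\pi_2(x)$ keeps its rational coordinates. The joint at $x$ is preserved. Hence the map $\varphi+\eps a$ sends some $k[\eps]$-point of $X$ to $\varphi(x)+\eps\,\de\varphi(x)$. This last point is a zero of $G+\eps\,\de G$, where $\de$ acts on the coefficients. As $G(s_1,\dots,s_6)$ vanishes identically on $X$, the section
\begin{equation}\label{anchor}
\sum_j\frac{\de G}{\de s_j}\,a(s_j)+(\de G)(s_1,\dots,s_6)\ \in H^0(X,L^d)
\end{equation}
vanishes at $x$. By the choice of the anchors, it is zero.

First order deformations of the immersion $\varphi|_{X^\circ}$, with fixed target, are classified by sections of its normal line bundle. The form $dG$ is generically injective on this bundle. So the vanishing of \eqref{anchor} says that the deformation $\varphi+\eps a$ is isomorphic to the one obtained by the base change $1+\eps\de$. In particular $X^\de$ is trivial over $X^\circ$. The restriction
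$$
H^1(X,\Theta_X)\to H^1(X^\circ,\Theta_X)
$$
is injective, because the complement has codimension at least two. Lemma~\ref{field} gives $\de=0$, and so $\delta\in T_bB$.

Now \eqref{anchor} says that $\varphi+\eps a$ is induced by a vector field on $X^\circ$. This field extends to $X$, so it is zero. Therefore $a(s)/s$ is independent of $s\in\Pi_i$. It is regular outside the finite set $\Bs\Pi_i$, hence constant. Thus $a$ is scalar on each $\Pi_i$ and moves none of our lines.

After subtracting the deformation given by $\delta\in T_bB$, only the $P_i$ can move. They do not, by the choice of the guides. This proves the claim.

\medskip

\emph{Step 5. Discarding joints.} Each $dg_e$ has a nonzero component on both of its curves, since their normal bundles are globally generated. By removing leaves one sees that the joints of a spanning tree have independent differentials. Complete these to a basis of the span of all the $dg_e$, chosen among the $dg_e$, and discard the other joints.

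The resulting linkage is connected and transversal. Its deformation space is smooth with tangent space $T_bB$, so it is the completion of $B$ at $b$. These conditions are open on $B$, and the proof is complete. \qed

\chapter{Springs and Murphy's law}

In this chapter we construct a family of linkages that varies a single quadratic coefficient of the potential (Proposition~\ref{spring}). We then use it to prove Theorem A.

\section{Springs}

Let $D=\{\xi=\eta=0\}$, with $\xi,\eta\in V$ general, and put $\nu=h^0(D,L)$. Choose general points $p=p_1,\dots,p_\nu$ and $p'_1,\dots,p'_\nu$ on $D$. Evaluation at either set of $\nu$ points is injective on $H^0(D,L)$. Since $\omega_D=L^2$, the Riemann--Roch theorem gives
\begin{equation}\label{rr}
H^0\bigl(D,L(p_1+\dots+p_\nu)\bigr)=H^0(D,L).
\end{equation}

Choose smooth linear sections $A_j\subset\{\xi=0\}$ and $A'_j\subset\{\eta=0\}$ meeting $D$ transversally at $p_j$ and $p_j'$ respectively. We let $A_1$ move in the family
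$$
A_1(t)=\{\xi=0,\ u=tu'\},\qquad u,u'\in V,\quad u(p)=0,\quad u'(p)\ne0,
$$
and keep the other curves constant. Apply Theorem~\ref{control} to these $2\nu$ curves, with joints avoiding the chosen points. We get a family over a connected \'etale neighbourhood $(Y,y_0)$ of $t=0$.

Add the constant curve $D$ and join it to these curves at the $2\nu$ chosen points. The first of these joints slides along $D$ as $t$ varies. The differentials of the new gaps restrict to a basis of $H^0(N_D)^\vee$. After shrinking $Y$, we therefore have connected transversal linkages $\Sigma_y$ whose deformation space is the completion of $Y$ at $y$, and $p$ is not a joint of $D$ for $y\ne y_0$. We call $\Sigma_y$ a \emph{spring}.

Let $N$ be the normal bundle of this family of nodal immersions. On each fibre $h^0(N)=h^1(N)=1$, and the sections of $N$ vanish on $D$, because $D$ is constant.

Fix a local parameter of $D$ at $p$, and let $v$ be a normal vector to $D$ at $p$. By Serre duality, on the generic fibre there is a section $n^v$ of $N(p)$ with residue $v$. Its restriction to $D$ is unique. Since the residue is constant, the derivative of this restriction with respect to $t$ is regular at $p$. Denote its value at $p$ by
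$$
\Gamma(v)\in N_{D,p}\otimes k(Y).
$$

\begin{lem}\label{green}
For general $v$, we have $v\wedge\Gamma(v)\ne0$.
\end{lem}

\begin{proof}
The product $n^v\wedge n^{v'}$ is a section of the dualizing sheaf whose only pole is $p$. So its residue there is zero. Differentiating in $t$ gives
$$
v\wedge\Gamma(v')+\Gamma(v)\wedge v'=0 .
$$
Thus the bilinear form $v\wedge\Gamma(v')$ is symmetric, and it suffices to show that $\Gamma\ne0$.

Let $\mathcal C$ be the family of nodal curves over $\cO_{Y,y_0}$. Trivialize $L$ near $p$ by $u'$, and put $\zeta=u/u'$. Near the sliding joint, $\mathcal C$ is defined by $\xi$ and $\psi=(\zeta-t)\eta$. The constant section $p$ is given by $\zeta=\eta=0$, and it passes through the node at $t=0$.

On the complement of this section, define a local section $n^0$ of $N$ by $n^0(\xi)=0$ and
$$
n^0(\psi)=\frac{\zeta-t}{\zeta}\ \text{ where }\zeta\ne0,\qquad
n^0(\psi)=0\ \text{ where }\eta\ne0 .
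$$
The two formulas agree on the overlap, where $\zeta=t$. The singular part of $n^0$ defines a class in $H^1(\mathcal C,N)$. This class vanishes on the generic fibre, as we saw above. The module $H^1(\mathcal C,N)$ is free, so the class is zero.

Hence there is a section $n$ of $N$ on $\mathcal C\setminus p$ such that $n-n^0$ is regular near $p$. On the generic fibre it is one of the $n^v$. Along $D$ we have
$$
n(\eta)=\frac1\zeta+\frac{\lambda(\zeta,t)}{\zeta-t},
$$
with $\lambda$ regular at $\zeta=t=0$.

For $t=0$, $n(\eta)$ is a rational section of $L$ on $D$. It has at most simple poles at the $p_j$. It is regular at the $p'_j$, because near these points $\eta$ belongs to the ideal of the nodal curve. By \eqref{rr} it has no poles, so $\lambda(0,0)=-1$. The constant term of $n(\eta)$ at $p$ is $-\lambda(0,t)/t$. It has a pole at $t=0$, so its derivative is not zero.
\end{proof}

Fix a smooth linear section $T$ through $p$ whose tangent direction, modulo that of $D$, satisfies Lemma~\ref{green}. Join $T$ to the curve $D$ of $\Sigma_y$ at $p$, with $D$ as first branch, and let $\tau$ be the variable of this joint. We make the auxiliary choices of Chapter 1 on $D$, on $T$ and at $p$ independently of $y$, which excludes finitely many $y$.

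Eliminate the joints of $\Sigma_y$ by Lemma~\ref{elim}, and set $r_T=0$. The gap at $p$ then vanishes, since $D$ is constant. So the potential becomes
$$
\kappa\,\tau^2+O(\tau^3),\qquad \kappa\in\widehat\cO_{Y,y}.
$$

\begin{prop}\label{spring}
The series $\kappa$ are the Taylor expansions of a single nonconstant rational function on $Y$.
\end{prop}

\begin{proof}
Consider the approximate deformations parametrized by the locus to which we restricted the potential. By Theorem~\ref{potential}, the $\eps_e$ of the spring vanish on it. The $o_c$ of the spring are $O(\tau^2)$: they are combinations of the derivatives in the eliminated directions, which vanish, and of the derivative along $Y$. At the new joint we have $\eps=2\kappa\tau+O(\tau^2)$.

Differentiate with respect to $\tau$ at $\tau=0$. On the spring we get a section of $N(p)$ over $\widehat\cO_{Y,y}$. Its residue $v$ is constant, nonzero and tangent to $T$, so the section agrees with $n^v$ on $D$. On $T$ we get the unique normal section with the prescribed pole at $p$, with polar part in $E_T$ at $q_T$, and with $r_T=0$. This section does not depend on $y$. Comparing the $z_3$-components at $p$, we find
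$$
2\kappa=\text{constant}-n^v(z_3)(p).
$$
This is a rational function on $Y$. Its derivative is a nonzero constant multiple of $v\wedge\Gamma(v)$.
\end{proof}

\section{Proof of Theorem A}

\begin{dhef}
A power series over $k$, in a specified set of variables, is \emph{realizable} if the potential of some connected linkage reduces to it.
\end{dhef}

\begin{teo}\label{universal}
Let $h_1,\dots,h_r\in k[x_1,\dots,x_n]$ vanish at the origin, and let $c(\sigma)$ be a quadratic form in $\sigma_1,\dots,\sigma_r$. After adjoining some variables on which it does not depend, the series
$$
\sum_i\sigma_ih_i(x)+c(\sigma)+\sum_{i\le j}y_{ij}\sigma_i\sigma_j
$$
is realizable.
\end{teo}

\begin{proof}
Choose linear forms whose squares are a basis of the quadratic forms in $\sigma$. List each of them twice, and denote the resulting list by $l_\alpha(\sigma)=\sum_il_{i\alpha}\sigma_i$. Let $T(v)$ be a one-parameter family of linear sections with $T(0)=T$, whose gap with $D$ at $p$ is $v+O(v^2)$.

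Let $B$ be a neighbourhood of the origin in the affine space with coordinates $x_j$ and $v_\alpha$. Apply Theorem~\ref{control}, with $\Xi=\{p\}$, to the following curves:
\begin{itemize}
\item[-] for each $i$, a constant copy of $D$ and the curve $T\bigl(h_i(x)-\sum_\alpha l_{i\alpha}v_\alpha\bigr)$;
\item[-] for each $\alpha$, the curve $T(v_\alpha)$.
\end{itemize}
Call the resulting linkage $\Lambda_0$. For each $i$, join the two corresponding curves at $p$, with variable $\sigma_i$. For each $\alpha$, take a spring $\Sigma_{y_\alpha}$ and join its curve $D$ to $T(v_\alpha)$ at $p$, with variable $\tau_\alpha$. This gives a connected linkage. The points $y_\alpha\in Y$ will be chosen at the end; no other choice depends on them.

The joints other than those indexed by $i$ have independent differentials. Their zero locus is $v=0$, and it has coordinates $x$ and $y$, where $y$ denotes local parameters of $Y$ at the points $y_\alpha$. Extend $x$ to functions of the curves of $\Lambda_0$, and each parameter to a function of the curves of its spring. Now eliminate these joints by Lemma~\ref{elim}. After multiplying each $\sigma_i$ by a unit of $k[[x]]$ with constant term $1$, we obtain
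\begin{equation}\label{almost}
\sum_i\sigma_ih_i(x)+\sum_{i\le j}R_{ij}(x,y,\sigma)\,\sigma_i\sigma_j .
\end{equation}

We compute the quadratic term at $x=0$. The vector $\tilde\sigma$ of Lemma~\ref{elim} is characterized by the fact that $\sum\tilde\sigma_e\,dg_e$ is a combination of the $dx$ and $dy$. Looking at the coefficient of $dv_\alpha$ gives $\tilde\tau_\alpha=l_\alpha(\sigma)$. The components of $\tilde\sigma$ on the joints of $\Lambda_0$ do not depend on the springs, because their curves $D$ are constant. Its components on the joints of the spring $\alpha$ are those occurring in the definition of $\kappa$, with $\tau=\tilde\tau_\alpha$.

By Theorem~\ref{potential} iii), the joints of a spring are coupled in $Q$ only with each other and with the joint $\tau_\alpha$. Consequently
$$
\sum_{i\le j}R_{ij}(0,y,0)\,\sigma_i\sigma_j=Q_0(\sigma)+\sum_\alpha\kappa_\alpha\,l_\alpha(\sigma)^2 .
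$$
Here $\kappa_\alpha$ is the expansion of $\kappa$ at $y_\alpha$, and $Q_0$ is a constant form, independent of the points $y_\alpha$.

By Proposition~\ref{spring}, $\kappa$ takes all but finitely many values at admissible points where $d\kappa\neq0$. Every element of $k$ is a sum of two such values. Since each square is listed twice, we can choose the $y_\alpha$ so that the displayed form equals $c$ at the origin, and so that $y\mapsto(R_{ij}(0,y,0))$ is a submersion.

The functions $y_{ij}=R_{ij}-R_{ij}(0)$, together with $x$ and $\sigma$, are then part of a coordinate system. In this system \eqref{almost} is the required series.
\end{proof}

\begin{proof}[Proof of Theorem A]
The first assertion follows from Theorem~\ref{universal} with $c=0$ and from Theorem~\ref{potential}. On the critical locus all the products $\sigma_i\sigma_j$ vanish, and modulo the ideal $(\sigma)$ the equations become $h_1=\dots=h_r=0$. This proves the second assertion.

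It remains to treat an arbitrary complex point $z$ of a scheme $Z$ of finite type over $k$. Apply what we have proved at a closed point to which $z$ specializes. By Artin approximation \cite{Ar}, schemes of finite type over $k$ with isomorphic complete local rings at closed points have a common \'etale neighbourhood. So $\overline{\mathcal M}_g(X,\beta)_{\mathrm{red}}$ and $Z_{\mathrm{red}}\times\A^N$ have one. Its image in $Z$ is open, hence contains $z$.
\end{proof}

\chapter{Isolated singularities}

In this chapter we prove Theorem B. The tool is an approximate restriction of potentials to smooth subspaces. It allows us to correct a potential one degree at a time.

\section{Restriction of potentials}

\begin{prop}\label{restrict}
Let $\Phi$ be a sum of realizable series of order at least three, in disjoint nonempty sets of variables. Let $(x,y)$ be any formal coordinate system, and suppose that
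$$
\frac{\de\Phi}{\de y_i}(x,0)\in(x)^a\quad\text{for all }i,
$$
with $a\ge2$. Then there is a realizable $\Psi(x)$ with $\Psi\equiv\Phi(x,0)$ modulo $(x)^{2a}$.
\end{prop}

\begin{proof}
Let $\Lambda$ be the disjoint union of linkages realizing the summands. In suitable coordinates $W_\Lambda=\Phi(x,y)+q(w)$, with $q$ nondegenerate. The tangent space $H^0(C,N)$ of $\Def(f_\Lambda)$ is the space $w=0$.

A nonzero section of $N$ is nonzero at the general point of some component. So we can choose distinct points $p_j\in C$, away from the joints and the $q_c$, and smooth linear sections $T_j$ through them, transversal to $C$, such that the functionals
$$
n\longmapsto n(p_j)\ \text{ modulo the tangent line of }T_j
$$
form a basis of $H^0(C,N)^\vee$. Every connected component of $C$ has a nonzero tangent space, so it contains one of the $p_j$.

Move $T_j$ in a one-parameter family $T_j(v_j)$ whose gap at $p_j$ has nonzero derivative. The gap between $T_j(v_j)$ and the universal approximate deformation of $\Lambda$ is then a unit times $v_j-\rho_j(x,y,w)$. By our choice, the series $\rho_j(x,y,0)$ form a coordinate system.

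Let $b$ be a second copy of the variables $x$. Choose polynomials
$$
v_j(b)\equiv\rho_j(b,0,0)\pmod{(b)^a}.
$$
Apply Theorem~\ref{control} to the curves $T_j(v_j(b))$, with joints avoiding the $p_j$, and join these curves to $\Lambda$ at the $p_j$. The new linkage is connected.

Use Lemma~\ref{elim} to eliminate the joints supplied by Theorem~\ref{control}. By \eqref{unglue} and Theorem~\ref{potential}, after rescaling the variables $\tau_j$ of the new joints by units, the potential reduces to
$$
\Phi(x,y)+q(w)+\sum_j\tau_j\bigl(v_j(b)-\rho_j(x,y,w)\bigr)+O(\tau^2).
$$
Put $b'=b-x$. The Hessian in the variables $\bigl((b',y),\tau,w\bigr)$ has the form
$$
\begin{pmatrix}0&{}^tA&0\\ A&*&*\\ 0&*&\operatorname{Hess}q\end{pmatrix}
$$
with $A$ invertible, so it is nondegenerate. Let $\Psi(x)$ be the series obtained by eliminating these variables.

At $b'=y=\tau=w=0$, the function equals $\Phi(x,0)$, and its derivatives in the eliminated variables lie in $(x)^a$. Hence the critical point has coordinates in $(x)^a$. By Taylor's formula, the critical value $\Psi$ differs from $\Phi(x,0)$ by an element of $(x)^{2a}$.
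\end{proof}

\begin{lem}\label{powers}
For every $d\ge3$, the series $x^d$ in one variable is realizable.
\end{lem}

\begin{proof}
Every series in one variable of order $d$ becomes $x^d$ after a change of coordinate. So it suffices to realize one such series.

Let $d=2j+1$. Theorem~\ref{universal}, with $n=0$, $r=1$ and $h_1=c=0$, realizes $y\sigma^2$ with some additional variables. Restrict to the smooth curve on which $\sigma=y^j$ and the additional variables vanish. The derivative with respect to $\sigma$ is $2y^{j+1}$ there. Proposition~\ref{restrict}, with $a=j+1$, gives a realizable series $y^{2j+1}+O(y^{2j+2})$.

Let $d=2j$. Theorem~\ref{universal} realizes $\sigma x^j+(1+y)\sigma^2$ with some additional variables. This reduces to $-x^{2j}/(4+4y)$, which becomes $x^{2j}$ after rescaling $x$. Proposition~\ref{restrict}, with $a$ large, removes all the other variables.
\end{proof}

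\section{Proof of Theorem B}

\begin{teo}\label{jets}
For every $F\in(x)^3\subset k[[x_1,\dots,x_n]]$ and every $d\ge3$, there is a realizable series $\Psi(x)$ with $\Psi\equiv F$ modulo $(x)^d$.
\end{teo}

\begin{proof}
The zero series in $n$ variables is realizable, by Theorem~\ref{control} with $B=\A^n$. This settles the cases $d=3$ and $n=0$.

Suppose that $n>0$ and that $\Psi$ has been found for some $d$. Since $k$ is algebraically closed of characteristic zero, the part of degree $d$ of $F-\Psi$ is a sum $\sum_il_i(x)^d$ of powers of linear forms. By Lemma~\ref{powers},
$$
\Phi=\Psi(x)+\sum_i\bigl(l_i(x)+y_i\bigr)^d
$$
is a sum of realizable series in the separate variables $x$ and $l_i(x)+y_i$. Its derivatives in the $y_i$, at $y=0$, lie in $(x)^{d-1}$. Proposition~\ref{restrict} gives a realizable series congruent to $\Psi+\sum l_i^d$ modulo $(x)^{2d-2}$. Since $2d-2\ge d+1$, it is congruent to $F$ modulo $(x)^{d+1}$.
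\end{proof}

\begin{proof}[Proof of Theorem B]
By the splitting lemma, $F$ reduces to a series of order at least three. Adding a nondegenerate quadratic form in new variables does not change the critical locus. So the second assertion follows from Theorems~\ref{jets} and~\ref{potential}.

Suppose that the critical point of $F$ is isolated, with Milnor number $\mu$. By the finite determinacy theorem \cite[Section I.2.2]{GLS}, every series congruent to $F$ modulo $(x)^{\mu+2}$ is obtained from $F$ by a change of coordinates. The first assertion is therefore the case $m=\mu+2$ of the second.
\end{proof}

\end{document}
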